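\documentclass[sigconf,nonacm]{acmart}

\usepackage{amsmath,amsthm,booktabs}

\newcommand{\bbn}{\mathbb{N}}
\newcommand{\bbz}{\mathbb{Z}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\FF}{\mathbf{F}}
\newcommand{\NEXP}{\textup{\textbf{NEXPTIME}}}
\newcommand{\PSPACE}{\textup{\textbf{PSPACE}}}
\newcommand{\EXPSPACE}{\textup{\textbf{EXPSPACE}}}
\newcommand{\EXP}{\mathrm{exp}}
\newcommand{\eff}{\mathrm{eff}}
\newcommand{\cost}{\mathrm{cost}}
\newcommand{\size}{\mathrm{size}}
\newcommand{\base}[1]{{#1}{\downarrow}}
\newcommand{\dist}[1]{\langle #1\rangle}
\newcommand{\Mul}{\mathsf{Mul}}
\newcommand{\Test}{\mathsf{Test}}
\newcommand{\Fwd}{\mathsf{Fwd}}
\newcommand{\Bwd}{\mathsf{Bwd}}
\newcommand{\Cell}{\mathsf{Cell}}
\newcommand{\Row}{\mathsf{Row}}
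\newcommand{\Block}{\mathsf{Block}}
\newcommand{\Body}{\mathsf{Body}}

\begin{document}

\title{Reachability for One-Dimensional Grammar Vector Addition Systems Is NEXPTIME-Complete}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Grammar vector addition systems (GVAS), or pushdown VASS, combine counters with recursion. In dimension one, the known upper bounds for reachability are Ackermannian in general and $\FF_{2k}$ for thin systems of index $k$, while the known lower bound is \PSPACE. We prove that reachability for 1-GVAS is \NEXP-complete, and so is coverability. The upper bound needs neither thinness nor a bound on the index. It follows from a descent property of cheapest derivation trees, which yields witnesses with a compressed description of exponential size. The lower bound holds already for thin 1-GVAS, and uses the single counter as a read-only memory with exponentially many cells.
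\end{abstract}

\maketitle

\section{Introduction}
\label{section:intro}
Vector addition systems with states (VASS) are finite automata whose counters must stay nonnegative and cannot be tested for zero. Their reachability problem is Ackermann-complete~\cite{LS19,CO21,Ler21}, and it is \PSPACE-complete when there are two counters~\cite{BFGHM}.

Adding recursion leads to grammar vector addition systems (GVAS), in which a context-free grammar generates the admissible sequences of counter updates. GVAS and pushdown VASS translate into each other in polynomial time. Even one counter has proved difficult. Leroux, Sutre and Totzke showed that coverability for 1-GVAS is decidable, in \EXPSPACE~\cite{LST15}. Englert et al.\ showed that it is \PSPACE-hard~\cite{EHLLLS}. Bizi\`ere and Czerwi\'nski proved that reachability for 1-GVAS is decidable, and conjectured that it is elementary~\cite{BC25}. Decidability in every dimension was then established by Guttenberg, Keskin and Meyer~\cite{GKM25}.

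The known complexity bounds for reachability pass through \emph{thin} GVAS, where a nonterminal never derives two copies of itself. These are the GVAS of finite index studied by Atig and Ganty~\cite{AG11}. For thin 1-GVAS of index $k$, the results of Guttenberg, Czerwi\'nski and Lasota~\cite{GCL25} give the upper bound $\FF_{6k-4}$, where $\FF_d$ is the $d$-th fast-growing complexity class~\cite{Sch16}. Xue and Fu improved this to $\FF_{2k}$ by extending the KLM decomposition to derivation trees~\cite{XF26}. Through the reduction to the thin case in~\cite{BC25}, these results give an Ackermannian bound for all 1-GVAS.

The main obstacle is that a thin 1-GVAS can have a finite reachability set of Ackermannian size. An algorithm that enumerates bounded quantities therefore cannot be primitive recursive. One has to show instead that huge counter values, although reachable, are never needed.

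\emph{Our contribution.} We determine the complexity of both problems.

\begin{theorem}
\label{theorem:main}
The reachability problem and the coverability problem for 1-GVAS are \NEXP-complete. The upper bound holds for arbitrary 1-GVAS with numbers in binary. The lower bound holds for thin 1-GVAS with terminals in $\{-1,0,1\}$ and with source and target $0$.
\end{theorem}

In particular, the $\FF_{2k}$ bound of~\cite{XF26} drops to \NEXP{} for all $k$ simultaneously, and the conjecture of~\cite{BC25} is true. Our hardness proof uses unbounded index, so we do not claim that \NEXP{} is optimal for a fixed $k$.

For the upper bound, we cut derivation trees at nodes whose validity is evident and study the cheapest of the resulting trees. The key step is a \emph{descent lemma}: if a nonterminal increases the counter by more than an exponential threshold, then the output can be lowered in small equal steps, from the same input and at a smaller cost. Consequently a cheapest tree never places a large gain next to a large loss. What remains splits into runs of 2-VASS and into recursions that contain only logarithmically many large calls. Both have short descriptions.

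For the lower bound, the grammar guesses one doubly exponential number and multiplies it by exponentially many fractions close to $1$. A final comparison forces all these multiplications to be nearly exact. The residues of the counter at different scales then behave like memory cells that can be read more than once, which is enough to check a tiling.

Several ideas come from earlier work. Optimal and truncated derivation trees, weak multiplication by a grammar, and the reading of a linear recursion as a 2-VASS all appear in~\cite{LST15}. Our free facts are a variant of the observation in~\cite{BC25} that branching nonterminals are simple far from the axes. Xue and Fu divide trees along strongly connected components, as we do, and they name the analysis of smallest derivation trees as a possible way below Ackermann~\cite{XF26}. Cutting between record values is the hill-cutting technique of Valiant and Paterson~\cite{VP75}. Forcing weak multiplications to be exact through a telescoping product of fractions is due to Czerwi\'nski et al.~\cite{CLLLM20}. The descent lemma and the memory construction are the new ingredients.

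\emph{Outline.}
Section~\ref{section:preliminaries} fixes the notation and quotes two results.
Section~\ref{section:GVAS} presents 1-GVAS and their basic properties.
Section~\ref{section:truncated} introduces truncated trees and proves the descent lemma.
Section~\ref{section:decomposing} decomposes optimal trees.
Section~\ref{section:certificates} derives the upper bound, and Section~\ref{section:lower} proves the lower bound.

\section{Preliminaries}
\label{section:preliminaries}
We write $[x,y]$ for the set of integers from $x$ to $y$, and $\log$ for the binary logarithm. For a real number $x$, let $\dist{x}$ be its distance to the nearest integer. When a grammar $\GG$ is fixed, $\EXP$ stands for a quantity bounded by $2^{\pi(\size(\GG))}$, where $\size(\GG)$ is the length of the binary description of $\GG$ and $\pi$ is a polynomial independent of all data. Such a quantity is called \emph{exponential}.

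We use Pottier's bound in the following form. It is obtained from the homogeneous case~\cite{Pottier} by adding one variable. Inequalities are covered by adding slack variables.

\begin{lemma}[Pottier]
\label{lemma:pottier}
Consider a system of $m$ linear equations in $n$ variables whose coefficients and constants are integers of absolute value at most $R$. For every solution $\mathbf{x}\in\bbn^n$ there is a solution $\mathbf{x}'\in\bbn^n$ with $\mathbf{x}'\leq\mathbf{x}$ whose entries are at most $(1+(n+1)R)^m$.
\end{lemma}

A \emph{2-VASS} is a finite directed graph whose edges carry vectors of $\bbz^2$. A \emph{run} follows a path and adds its vectors to a pair of counters, which must stay in $\bbn^2$. Blondin et al.\ proved that runs can be flattened~\cite[Theorem~1]{BFGHM}.

\begin{lemma}[Flatness]
\label{lemma:flat}
Suppose a 2-VASS has $n$ states and entries of absolute value at most $R$. If there is a run between two configurations, then there is one along a path
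\[\alpha_0\beta_1^{j_1}\alpha_1\cdots\beta_p^{j_p}\alpha_p,\]
where the $\beta_i$ are cycles and $|\alpha_0\beta_1\alpha_1\cdots\beta_p\alpha_p|\leq(n+R)^{O(1)}$.
\end{lemma}

\section{Grammar Vector Addition Systems}
\label{section:GVAS}
A \emph{1-GVAS} $\GG$ is a context-free grammar whose terminals are integers. Its start symbol is $S_0$. We assume that every rule has the form $X\rightarrow AB$ or $X\rightarrow u$ with $u\in\bbz$, and that every nonterminal derives a word of terminals. This normal form is computable in polynomial time. Let $q$ be the number of nonterminals, and let $U\geq1$ be the least positive bound on the absolute values of the terminals. Until the end of Section~\ref{section:certificates} we fix $\GG$ and the exponential constants
\begin{gather*}
N=2^{9q^2}U,\qquad C=4N^4,\qquad D=N^{10},\\
L=qD^2,\qquad K=L^{5(q+1)}.
\end{gather*}
The \emph{mirror} of $\GG$ is obtained by reversing all right-hand sides and negating all terminals. It has the same constants.

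\subsection{Components and Thinness}
The \emph{production graph} has the edges $(X,A)$ and $(X,B)$ for each rule $X\rightarrow AB$. Its strongly connected components are called \emph{components}. The \emph{level} of $X$ is the largest number of components met by a path starting in $X$. Levels lie in $[1,q]$, and a nonterminal derivable from $X$ either belongs to the component of $X$ or has a smaller level.

The grammar is \emph{thin} if there is no rule $X\rightarrow AB$ with $X,A,B$ in one component. Its \emph{index} is the least $k$ such that every generated word has a derivation with at most $k$ nonterminals present at any time. The upper bound uses neither notion.

\subsection{Derivation Trees}
A derivation tree is \emph{complete} if all its leaves are terminals. Its \emph{effect} is then the sum of its leaves. Let $E_X$ be the set of effects of complete trees of $X$, that is, with root $X$.

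A \emph{segment} is a derivation tree with exactly one nonterminal leaf, its \emph{hole}. Its \emph{left effect} and \emph{right effect} are the sums of the terminals on the two sides of the hole, and its \emph{effect} is their sum. A \emph{cycle at $X$} is a segment whose root and hole are both $X$. We write $\theta[\TT]$ for the result of plugging $\TT$ into the hole of $\theta$, and $\theta^j$ for $j$ nested copies of a cycle. To \emph{insert} a cycle $\theta$ at a node is to replace the subtree $\TT$ at that node by $\theta[\TT]$. The \emph{weight} of a tree is the sum of $\max\{1,|u|\}$ over its terminal leaves $u$.

\emph{Facts.} A \emph{fact} is a triple $F=(X,l,r)$ with \emph{input} $l\in\bbn$ and \emph{output} $r\in\bbn$. Its effect is $\eff(F)=r-l$ and its \emph{norm} is $\max\{l,r\}$. Its level and component are those of $X$. A \emph{witness} for $F$ is a complete tree of $X$ with effect $r-l$ such that every prefix of its yield has sum at least $-l$. A fact is \emph{true} if it has a witness. A witness for $F$ is also a witness for every \emph{lift} $(X,l+c,r+c)$ with $c\in\bbn$. Moreover, $(X,l,r)$ is true in $\GG$ if and only if $(X,r,l)$ is true in the mirror.

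\emph{Programs.} We compress trees by tree straight-line programs (see~\cite{Lohrey}). A \emph{program} is a list of lines. Each line defines a complete tree or a segment from objects defined earlier, in one of three ways.
\begin{enumerate}
\item It applies a rule $X\rightarrow u$.
\item It applies a rule $X\rightarrow AB$ to two complete trees, or to one complete tree and a hole.
\item It plugs a complete tree or a segment into a segment.
\end{enumerate}
A tree of weight $w$ is defined by $O(w)$ lines. Given a cycle $\theta$, repeated squaring defines $\theta^j$ with $O(\log(j+2))$ further lines.

\subsection{Effects and Pumping}
The first lemma is a quantitative form of Parikh's theorem. It is proved in Appendix~\ref{section:appendix}.

\begin{lemma}[Effects]
\label{lemma:effects}
Let $e\in E_X$.
\begin{enumerate}
\item Some complete tree of $X$ has effect $e$, has weight at most $C(|e|+1)$, and is defined by $\EXP\cdot\log(|e|+2)$ lines.
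\item If $e\geq2N^2J$ for an integer $J\geq1$, then there is $\delta\in[1,N]$ such that $e+j\delta\in E_X$ for all integers $j\geq-J$.
\item For every $m\geq1$, some complete tree of $X$ has weight at most $3N^2m$ and effect congruent to $e$ modulo $m$.
\item If $e>N$, then a cycle of weight at most $N$ and positive effect can be inserted into some complete tree of $X$ of weight at most $N$. In particular, $\sup E_X=+\infty$.
\end{enumerate}
\end{lemma}

\begin{definition}
A cycle is \emph{pumping} if both its left effect and its effect are positive. A component $\CC$ is \emph{pumping} if there is a pumping cycle at one of its nonterminals. It is \emph{elastic} if there is a rule $Y\rightarrow Y'B$ with $Y,Y'\in\CC$ and $\sup E_B>N$.
\end{definition}

\begin{lemma}
\label{lemma:components}
Let $\CC$ be a component that is not pumping.
\begin{enumerate}
\item If $Y\rightarrow AY'$ is a rule with $Y,Y'\in\CC$, then $\sup E_A\leq N$.
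\item If $\CC$ is elastic, then no cycle at a nonterminal of $\CC$ has positive left effect.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Extend the rule to a cycle at $Y$. If $\sup E_A>N$, Lemma~\ref{lemma:effects}(4) lets us make its left effect arbitrarily large without changing its right effect. The cycle then becomes pumping.

(2) Suppose a cycle $\theta$ at $X\in\CC$ has positive left effect. Take a cycle $\theta'$ at $X$ through the rule $Y\rightarrow Y'B$. For large $j$, the cycle $\theta^j[\theta']$ has positive left effect. Choosing a tree of $B$ with large effect makes it pumping.
\end{proof}

In pumping and in elastic components, a modest input suffices to realize every nonnegative effect. The proof is also in Appendix~\ref{section:appendix}.

\begin{lemma}[High inputs]
\label{lemma:high}
Let $X$ belong to the component $\CC$, and let $e\in E_X$ with $e\geq0$.
\begin{enumerate}
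\item If $\CC$ is pumping and $l\geq D$, then $(X,l,l+e)$ has a witness defined by $\EXP\cdot\log(e+2)$ lines.
\item If $\CC$ is elastic and $l\geq D\log(e+2)$, then $(X,l,l+e)$ is true.
\end{enumerate}
\end{lemma}

\subsection{Related Problems}
Both problems take as input $\GG$ and $s,t\in\bbn$. \emph{Reachability} asks whether $(S_0,s,t)$ is true. \emph{Coverability} asks whether $(S_0,s,t')$ is true for some $t'\geq t$. Coverability reduces to reachability by appending to $S_0$ a nonterminal that generates $(-1)^*$, and this reduction preserves thinness. So it suffices to prove the upper bound for reachability and the lower bound for coverability. Table~\ref{tab:comparison} compares our bounds with the earlier ones.

\begin{table}
\caption{Complexity in dimension one}
\label{tab:comparison}
\small
\begin{tabular}{lll}
\toprule
\textbf{Problem} & \textbf{Previously} & \textbf{This paper}\\
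\midrule
Reachability, index $k$ & in $\FF_{2k}$~\cite{XF26} & in \NEXP\\
\midrule
Reachability, & \PSPACE-hard~\cite{EHLLLS}, & \NEXP-\\
thin or general & Ackermannian~\cite{BC25,XF26} & complete\\
\midrule
Coverability, & \PSPACE-hard~\cite{EHLLLS}, & \NEXP-\\
thin or general & in \EXPSPACE~\cite{LST15} & complete\\
\bottomrule
\end{tabular}
\end{table}

\section{Truncated Trees}
\label{section:truncated}

\subsection{Free Facts and Costs}

\begin{definition}
A fact $(X,l,r)$ with effect $e$ is \emph{free} if $e\in E_X$ and one of the following holds.
\begin{itemize}
\item[(F1)] $\min\{l,r\}\geq C(|e|+1)$.
\item[(F2)] $e\geq0$, $l\geq D$, and the component of $X$ is pumping.
\item[(F3)] The fact $(X,r,l)$ satisfies (F2) in the mirror.
\end{itemize}
\end{definition}

By Lemmas~\ref{lemma:effects}(1) and~\ref{lemma:high}(1), a free fact is true and has a witness defined by $\EXP\cdot\log(|e|+2)$ lines. Lifts of free facts are free.

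\begin{definition}
A \emph{truncated tree} is a finite binary tree labeled by facts such that:
\begin{enumerate}
\item every inner node $(X,l,r)$ has children $(A,l,m)$ and $(B,m,r)$ for some rule $X\rightarrow AB$;
\item every leaf is free, or is $(X,l,l+u)$ for some rule $X\rightarrow u$.
\end{enumerate}
Its \emph{cost} is the sum of $1+|\eff(v)|$ over all its nodes $v$.
\end{definition}

We identify a node with its label when no confusion arises. A fact $F$ is true if and only if it is the root of a truncated tree. In that case $\cost(F)$ is the least cost of such a tree, and a tree of this cost is \emph{optimal}. The following properties are immediate.
\begin{itemize}
\item Subtrees of optimal trees are optimal.
\item A free fact $F$ has cost $1+|\eff(F)|$, and it occurs in an optimal tree only as a leaf.
\item Lifting a fact does not increase its cost.
\end{itemize}
The definitions are invariant under mirroring. Hence every statement about positive effects has a mirror version about negative effects, with inputs and outputs exchanged.

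\emph{Colors.} Let $(X,l,r)$ be a true fact that has nonnegative effect and is not free. Its \emph{color} is $(X,l)$ if its component is pumping, and $X$ otherwise. In the first case $l<D$ by (F2). So there are at most $qD$ colors.

\begin{lemma}
\label{lemma:colors}
Let $v=(X,l,r)$ be a proper ancestor of $v'=(X,l',r')$ in a truncated tree, and suppose that they have the same color. If $\eff(v)>\eff(v')$, or if the component of $X$ is elastic, then $l'\leq l$.
\end{lemma}

\begin{proof}
If the component is pumping, then $l'=l$. Otherwise, replace the nodes hanging off the path from $v$ to $v'$ by witnesses. This gives a cycle at $X$ with left effect $l'-l$ and effect $\eff(v)-\eff(v')$. The cycle is not pumping, which settles the first case. The second case is Lemma~\ref{lemma:components}(2).
\end{proof}

\subsection{Descent}

\begin{lemma}[Descent]
\label{lemma:descent}
Let $J\geq L$ be an integer. Let $F=(X,l,r)$ be a true fact of level $h$ with $\eff(F)\geq J^{5(h+1)}$. There is $\delta\in[1,L]$ such that, for every $j\in[1,J]$, the fact $(X,l,r-j\delta)$ is true and
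\[\cost(X,l,r-j\delta)\leq\cost(F)-j\delta.\]
The inequality is strict if $F$ is not free.
\end{lemma}

We call such a $\delta$ a \emph{$J$-period} of $F$.

\begin{proof}
Note that $C$, $D$ and $qD+1$ are at most $J$, and that $j\delta\leq J^2$.

The conclusion holds for every free fact of effect at least $J^5$. Indeed, Lemma~\ref{lemma:effects}(2) provides $\delta\leq N$, and the lowered facts are free by the same clause (F1) or (F2).

For the other facts we use induction on $h$ and, for fixed $h$, on the cost. Take an optimal tree for $F$ and put
\[H=J^{5h},\qquad\Delta=J^3H,\]
so that $\eff(F)\geq J^2\Delta$. Call a node \emph{ready} if its effect is at least $H$ and it is free or has level less than $h$. Every ready node has a $J$-period.

\emph{Step 1: Following a path.} We define nodes $v_i=(X_i,l_i,r_i)$ with effects $e_i$, starting from the root $v_0$. We stop at $v_i$ if it is ready or if $e_i<(J^2-1)\Delta$. Otherwise $v_i$ is not free and $e_i>U$, so it has two children. If the right child has effect at least $H$, it becomes $v_{i+1}$. If not, the left child becomes $v_{i+1}$, and we call the right child a \emph{side node}. In both cases $e_{i+1}\geq H$. Let $v_p$ be the last node. Since the root is not ready, $p\geq1$.

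\emph{Step 2: Side nodes can be moved.} Since $C\leq J$, we have:
\begin{itemize}
\item[$(*)$] A fact $(B,l',r')$ with effect $e\in E_B$ satisfies (F1) whenever $|e|\leq2\Delta$ and $r'\geq(J^2-2)\Delta$.
\end{itemize}
We claim that every side node has effect greater than $-2\Delta$. Suppose not. Then some $v_i$ has children $(A,l_i,m)$ and $(B,m,r_i)$ with $r_i-m\leq-2\Delta$. The left child has effect at least $J^2\Delta$, level at most $h$, and smaller cost than $F$. By induction it has a $J$-period $\delta$. The mirror version of Lemma~\ref{lemma:effects}(2) gives $\delta'\in[1,N]$ with $r_i-m+\delta\delta'\in E_B$. Replace $m$ by $m-\delta\delta'$. The left fact stays true and becomes cheaper, and the effect of the right fact stays in $E_B$ and stays negative. Repeat this until that effect exceeds $-2\Delta$. At this point the right fact is free by $(*)$, because $r_i\geq e_i\geq(J^2-1)\Delta$. It is also cheaper than the original right child. We have found a cheaper tree for $v_i$, a contradiction.

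So each side node has effect strictly between $-2\Delta$ and $H$, and output at least $(J^2-1)\Delta$. By $(*)$ it is a free leaf. It remains free when its input and output are both lowered by at most $J^2$.

\emph{Step 3: The last node is ready.} In this case let $\delta$ be a $J$-period of $v_p$. Lower the outputs of $v_0,\dots,v_p$ by $j\delta$, and use an optimal tree for the new $v_p$. Lower the input and output of every side node by $j\delta$. The left children off the path are unchanged. This is a truncated tree for $(X,l,r-j\delta)$. We save $j\delta$ at the root and at least $j\delta$ at $v_p$, and no node becomes more expensive.

From now on $v_p$ is not ready. Then all of $v_0,\dots,v_p$ lie in the component of $X$, none of them is free, and $e_p<e_0-\Delta$.

\emph{Step 4: Many side nodes have large effect.} Suppose that at least $NJ$ side nodes have effect at least $2N^2$. By Lemma~\ref{lemma:effects}(2), each of these effects can be decreased by some $\delta\in[1,N]$ within the corresponding set $E_B$. Some $J$ of the side nodes share the same $\delta$. Decrease the effects of $j$ of them by $\delta$. Lower each $r_i$ by $\delta$ times the number of chosen side nodes below $v_i$, and relabel the side nodes accordingly. They remain free by $(*)$. We obtain a truncated tree for $(X,l,r-j\delta)$ that saves $j\delta$ at the root and $j\delta$ at the side nodes.

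\emph{Step 5: Cutting cycles.} It remains to treat the case where fewer than $NJ$ side nodes have effect at least $2N^2$. The drop $e_i-e_{i+1}$ is the effect of the sibling of $v_{i+1}$. A left sibling has effect at most $D$. This follows from $l_{i+1}<D$ if the component is pumping, and from Lemma~\ref{lemma:components}(1) if it is not. Hence fewer than $NJ$ steps drop by more than $D$, and each of them drops by less than $H$. Removing these steps splits the path into at most $NJ$ pieces. On one of the pieces, the effect falls in total by at least
\[\frac{\Delta}{NJ}-H\geq(J-1)H\geq J^5.\]

Call a node of this piece a \emph{record} if its effect is smaller than that of all earlier nodes of the piece. Consecutive records differ in effect by at most $D$, so there are at least $J^4$ records. Form $LJ$ disjoint blocks of $qD+1$ consecutive records. Each block contains two records $v_i,v_{i'}$ of the same color, with $i<i'$. We call $[i,i']$ a \emph{window}. Its drop $e_i-e_{i'}$ lies in $[1,qD^2]=[1,L]$, and $l_{i'}\leq l_i$ by Lemma~\ref{lemma:colors}. Some $J$ of the windows have the same drop $\delta$.

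Choose $j$ of these windows. For each chosen $[i,i']$, delete the nodes $v_i,\dots,v_{i'-1}$ and the subtrees hanging off them, and put $v_{i'}$ in the place of $v_i$. For a surviving node $v_t$, let $a\geq0$ be the sum of $l_i-l_{i'}$ over the chosen windows with $i'\leq t$. Let $b$ be the number of the other chosen windows. Relabel $v_t$ by
\[(X_t,\;l_t+a,\;r_t+a-b\delta).\]
If $t<p$ and the child of $v_t$ off the path is a left child, lift its subtree by $a$. If that child is a side node, add $a-b\delta\geq-J^2$ to its input and output, which keeps it free. For $t=p$ we have $b=0$, and we lift the whole subtree by $a$. The labels fit together at each cut because $e_i=e_{i'}+\delta$. The result is a truncated tree for $(X,l,r-j\delta)$. No surviving node has become more expensive, and a single deleted path node contributed more than $H\geq j\delta$ to the cost.
\end{proof}

Every true fact of effect at least $K$ therefore has an $L$-period. There is also one step size that works for all facts. Put
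\[M=L!,\qquad K^*=M^{5(q+1)}.\]
The logarithms of $M$ and $K^*$ are exponential.

\begin{corollary}
\label{corollary:uniform}
Suppose that $(X,l,l+e)$ is true, $K^*\leq e'\leq e$, and $e'\equiv e\pmod M$. Then $(X,l,l+e')$ is true.
\end{corollary}

\begin{proof}
Every $\delta\in[1,L]$ divides $M$. Apply Lemma~\ref{lemma:descent} repeatedly with $J=M$ and $j=M/\delta$.
\end{proof}

\section{Decomposing Optimal Trees}
\label{section:decomposing}
A fact is \emph{positive} if its effect is at least $K$, \emph{negative} if its effect is at most $-K$, and \emph{neutral} otherwise. In this section we reduce a positive fact to a small number of simpler facts.

\subsection{Spines}

\begin{lemma}[No cancellation]
\label{lemma:signs}
No node of an optimal tree has both a positive and a negative child.
\end{lemma}

\begin{proof}
Let the children be $(A,l,m)$ and $(B,m,r)$. Suppose one is positive and the other negative. Take $L$-periods of both, using the mirror for the negative one, and let $c$ be their product.

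If the left child is positive, then $(A,l,m-c)$ and $(B,m-c,r)$ are true and cheaper than the two children. If the right child is positive, the same holds for $(A,l-c,m)$ and $(B,m,r-c)$, hence for their lifts $(A,l,m+c)$ and $(B,m+c,r)$. Both cases contradict optimality.
\end{proof}

It follows that a positive node has no negative child, and that the children of a neutral node have effects of absolute value less than $2K$.

Let $v$ be a positive node of an optimal tree that is not free, and let $\CC$ be its component. Then $v$ has two children. A child \emph{continues} $v$ if it is positive, is not free, and belongs to $\CC$.

If the right child continues $v$, then the left child is neutral. Otherwise the left child is positive, so $\CC$ is pumping by Lemma~\ref{lemma:components}(1). The right child then has input at least $K\geq D$, so it is free by (F2), a contradiction. In particular, at most one child continues $v$.

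The \emph{spine} of $v$ is the maximal path $v=v_0,\dots,v_p$ in which each node continues its predecessor. Its \emph{siblings} are the siblings of $v_1,\dots,v_p$. We have shown the following.
\begin{itemize}
\item[(S1)] Each sibling, and each child of $v_p$, is neutral or positive. If it is positive, then it is free or has smaller level than $v$.
\item[(S2)] A positive sibling is a right child. Hence, if $\CC$ is not elastic, all siblings are neutral.
\end{itemize}

\subsection{Elastic Spines}
Define the exponential constants
\[\chi=qDL^2,\qquad K_1=(\chi K)^{5(q+1)},\qquad W=K_1+(\chi+1)K.\]
A sibling is \emph{large} if its effect is at least $2W$.

\begin{lemma}
\label{lemma:elastic}
Let $v_0,\dots,v_p$ be a spine in an elastic component, where $v_i$ has input $l_i$ and effect $e_i$.
\begin{enumerate}
\item For all $i\leq j$ we have $e_j\leq e_i+W$ and $l_j\leq l_0+W$.
\item There are at most $8C\ln(e_0+W)+1$ large siblings.
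\end{enumerate}
\end{lemma}

\begin{proof}
(1) Put $J=\chi K$. Each spine node of effect $e\geq K_1$ has a $J$-period $\delta$. Its \emph{type} consists of its color, $\delta$, and $e\bmod\delta$. There are at most $\chi$ types.

Suppose that $e_j>e_i+W$. Call a node from $v_i$ on a record if its effect exceeds that of all earlier nodes from $v_i$ on. Each step raises the effect by less than $K$, since no sibling is negative. So there are $\chi+1$ consecutive records of effect at least $K_1$. Two of them have the same type, say $v$ above $v'=(X,l',r')$. The difference $\rho=\eff(v')-\eff(v)$ is a positive multiple of their common period, and $\rho\leq J$. Therefore
\[\cost(X,l',r'-\rho)<\cost(v').\]
By Lemma~\ref{lemma:colors}, $v$ is a lift of $(X,l',r'-\rho)$. Hence $\cost(v)<\cost(v')$, which is impossible for an ancestor in an optimal tree.

If the component is pumping, then $l_j<D$. Otherwise colors are nonterminals. Starting from $v_0$, jump to the last node up to $v_j$ with the same nonterminal, take one step, and repeat. Jumps do not increase the input, by Lemma~\ref{lemma:colors}. There are fewer than $q$ steps, and each adds less than $K$ by (S2). Thus $l_j\leq l_0+qK$.

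(2) Let $w=(B,m,m+f)$ be a large sibling of $v_{i+1}$. By (S2), $m$ is the output of $v_{i+1}$. We claim that $m<3Cf$.

Suppose not. Let $\delta$ be an $L$-period of $v_{i+1}$, and let $\delta'\in[1,N]$ be given by Lemma~\ref{lemma:effects}(2) for $f\in E_B$. Put $c=\delta\delta'$, so that $c\leq f$ and $f+c\in E_B$. Lower $m$ by $c$. Since $v_{i+1}$ is not free, its cost falls by more than $c$. The new sibling $(B,m-c,m+f)$ satisfies (F1), because
\[m-c\geq(3C-1)f\geq C(2f+1).\]
Its cost is therefore $1+f+c\leq\cost(w)+c$. This contradicts the optimality of the subtree at $v_i$.

The claim gives $e_i=e_{i+1}+f\leq m+f\leq4Cf$. By (1), every later spine node has effect at most
\[e_i-f+W\leq e_i-f/2\leq\Bigl(1-\frac1{8C}\Bigr)e_i.\]
So the effects of the parents of the large siblings decrease by this factor each time. They start from at most $e_0+W$ and stay at least $1$.
\end{proof}

\subsection{Flattening}
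The \emph{base} of a true fact $F=(X,l,l+e)$ is
\[\base F=(X,g,g+e),\qquad g=\min\{l,\;(C+1)(|e|+1)\}.\]
Either $\base F=F$, or $\base F$ satisfies (F1). In both cases $\base F$ is true, $F$ is a lift of $\base F$, and $\cost(\base F)\leq\cost(F)$. The base of a free fact is free. Only exponentially many bases have an effect of absolute value less than $2W$.

A \emph{stretch} is a contiguous part of a spine without large siblings.

\begin{lemma}[Flattening]
\label{lemma:flattening}
Consider a stretch from a node with symbol $Y$ to a node with symbol $Y'$, and let $\BB$ be the set of bases of its siblings. There is a linear system over $\bbn$ in variables $l,r,l',r',x_1,\dots,x_p$, with exponentially many variables and constraints and with exponential coefficients, that has the following properties.
\begin{enumerate}
\item It has a solution in which $(Y,l,r)$ and $(Y',l',r')$ are the two ends of the stretch.
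\item For every solution, witnesses for $\BB$ and for $(Y',l',r')$ can be completed to a witness for $(Y,l,r)$ with $\EXP\cdot\log(2+\max_ix_i)$ further lines.
\end{enumerate}
\end{lemma}

\begin{proof}
We build a 2-VASS whose states include the nonterminals and whose counters hold the input and the output. Each step of the stretch gives a \emph{move}.
\begin{itemize}
\item A step by $X\rightarrow AX'$ whose left sibling has base $(A,g,g')$ gives a move from $X$ to $X'$ that adds $(-g,0)$ and then $(g',0)$.
\item A step by $X\rightarrow X'B$ whose right sibling has base $(B,g,g')$ gives a move from $X$ to $X'$ that adds $(0,-g')$ and then $(0,g)$.
\end{itemize}
A move consists of two edges through a private state. There are exponentially many distinct moves, and their entries are exponential. A move is executable exactly when the sibling that it requires is a lift of its base. So the stretch is a run. Conversely, every run between nonterminal states gives a segment, with witnesses for $\BB$ as side trees, that turns a witness for its last configuration into a witness for its first.

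Apply Lemma~\ref{lemma:flat} to the stretch. If a used cycle starts in a private state, unroll it once and rotate it so that it starts in a nonterminal. Then discard the unused cycles. We obtain a run along
\[\alpha_0\beta_1^{1+x_1}\alpha_1\cdots\beta_p^{1+x_p}\alpha_p,\]
where the $\alpha_i$ and $\beta_i$ are sequences of moves of exponential total length.

Now treat the $x_i$ and the end configurations as variables. The system states that the total displacement is $(l'-l,r'-r)$. It also states that the counters are nonnegative along each $\alpha_i$ and along the first and last iterations of each $\beta_i$. These conditions are linear. They imply nonnegativity in the other iterations, since the counters depend linearly on the iteration number. The segment is defined by repeated squaring of the cycles $\beta_i$.
\end{proof}

\subsection{The Decomposition}

\begin{lemma}[Decomposition]
\label{lemma:decomposition}
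There are an exponential constant $P$ and a number $n_0\leq2^P$ with the following property. Let $n\geq n_0$, and let $F$ be a true fact of norm at most $n$ that is neither neutral nor free. Then there is a set $\HH$ of at most $P\log n$ true facts of norm at most $n^P$ such that:
\begin{enumerate}
\item each member of $\HH$ is free, or has smaller level than $F$, or is neutral with the same level as $F$ and smaller cost;
\item witnesses for $\HH$ can be completed to a witness for $F$ with at most $(P\log n)^2$ further lines.
\end{enumerate}
\end{lemma}

\begin{proof}
By symmetry we assume that $F$ is positive. Take an optimal tree for $F$. We impose $n_0\geq W$ and $n_0\geq(C+4)(K^*+M)$ now, and two more conditions on $n_0$ below. The constant $P$ is chosen last.

\emph{The elastic case.} Suppose that the component of $F$ is elastic, and consider the spine of the root. By Lemma~\ref{lemma:elastic}(1), its nodes have norm at most $4n$. The children of its last node are not negative, so they have norm at most $5n$. Let $\HH$ consist of these two children, the large siblings, and the bases of the other siblings. Property (1) follows from (S1).

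By Lemma~\ref{lemma:elastic}(2), the large siblings cut the spine into $\EXP\cdot\log n$ stretches. For each stretch, take the system of Lemma~\ref{lemma:flattening} and fix $l,r,l',r'$ to their actual values. By Lemma~\ref{lemma:pottier} it has a solution with entries at most $n^{\EXP}$. So each stretch needs $\EXP\cdot\log n$ lines, which gives (2).

\emph{The inelastic case.} Suppose that the component of $F$ is not elastic. Here the spine may reach values much larger than $n$, so we treat several spines together.

Call a node \emph{open} if it is positive, is not free, and belongs to a component that is not elastic. Take the spine of the root, then the spines of the open children of its last node, and so on. Levels decrease by (S1), so we get at most $2^q$ spines. Each is a stretch with neutral siblings, by (S2). The children of their last nodes that are not open are called \emph{exits}. An exit is neutral, or positive and free, or positive and in an elastic component. In the last case it has smaller level than $F$.

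We form one linear system over $\bbn$. It contains a copy of the system of Lemma~\ref{lemma:flattening} for each spine. The variables $l,r$ of the first spine are fixed to the input and output of $F$. For each spine we add a variable $m$, and we assign the pairs $(l',m)$ and $(m,r')$ to the two children of its last node. If such a child is open, its pair is equated with the variables $l,r$ of its own spine. If it is an exit $w=(B,l_w,l_w+e_w)$, its pair, now written $(l,r)$, is constrained as follows.
\begin{itemize}
\item If $e_w<K^*$, we require that $r=l+e_w$ and that $l$ is at least the input of $\base w$.
\item If $e_w\geq K^*$, let $\hat e_w\in[K^*,K^*+M-1]$ be congruent to $e_w$ modulo $M$. With a new variable $y_w$, we require
\[r=l+\hat e_w+My_w.\]
We also require $l\geq C(r-l+1)$ if $w$ satisfies (F1), and $l\geq\min\{l_w,n\}$ if it does not.
\end{itemize}

Including slack variables, the system has at most $P_0$ variables and $P_0$ equations, where $P_0$ is exponential and independent of $n$. We take $n_0\geq P_0+2$ so large that it exceeds the exponential coefficients of the system. Then all coefficients and constants are at most $n$. We also take $n_0$ so large that
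\[D\log(n^{3P_0}+2)\leq n\qquad\text{for all }n\geq n_0.\]
All our conditions can be met with $\log n_0$ exponential.

The optimal tree and Lemma~\ref{lemma:flattening}(1) provide a solution. By Lemma~\ref{lemma:pottier}, there is a solution \emph{below it} whose entries are at most $n^{3P_0}$. Fix this smaller solution, and let $F_w=(B,l,r)$ be the fact that it assigns to an exit $w$.

If $e_w<K^*$, then $F_w$ is a lift of $\base w$. Let $e_w\geq K^*$, and put $e=r-l$. Since $y_w$ has not increased, we have $K^*\leq e\leq e_w$ and $e\equiv e_w\pmod M$. By Corollary~\ref{corollary:uniform}, the fact $(B,l_w,l_w+e)$ is true, and in particular $e\in E_B$. We distinguish three cases.
\begin{itemize}
\item If $w$ is free, then $F_w$ is free, by (F1) or by (F2).
\item If $w$ is not free and $l\geq l_w$, then $F_w$ is a lift of the true fact $(B,l_w,l_w+e)$.
\item If $w$ is not free and $l<l_w$, then $l\geq n\geq D\log(e+2)$. The component of $B$ is elastic, so $F_w$ is true by Lemma~\ref{lemma:high}(2).
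\end{itemize}
In the last two cases $F_w$ has smaller level than $F$.

Let $\HH$ consist of the bases of all siblings of the spines, the facts $\base w$ for exits with $e_w<K^*$, and the facts $F_w$ for the other exits. This set has exponential size and satisfies (1). Applying Lemma~\ref{lemma:flattening}(2) to the spines from the bottom up gives a witness for $F$ with $\EXP\cdot\log n$ further lines.
\end{proof}

\section{Small Certificates}
\label{section:certificates}

\begin{theorem}
\label{theorem:certificate}
If $(S_0,s,t)$ is true, then it has a witness defined by a program whose number of lines is exponential in the binary size of $(\GG,s,t)$.
\end{theorem}

\begin{proof}
Write $F'\prec F$ if $F'$ has smaller level than $F$, or the same level and smaller cost. Let $\NN$ be the set of bases of true neutral facts. It has exponential size. We will define a witness for each member of $\NN$ once and then share it. Enlarging $P$ if necessary, we assume that every free fact of norm at most $n$, for $n\geq n_0$, has a witness defined by $P\log n$ lines.

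\emph{Facts that are not neutral.} Let $F$ be true and not neutral, with norm at most $n\geq n_0$. Put $\Lambda=P^{q+1}\log n$. We claim that
\[T(n)=(2\Lambda)^{q+1}\]
lines suffice to define a witness for $F$, given witnesses for the members of $\NN$ that precede $F$ in the order $\prec$.

If $F$ is free, this is clear. Otherwise apply Lemma~\ref{lemma:decomposition}, and treat each member of $\HH$ as follows.
\begin{itemize}
\item If it is free, define a witness directly.
\item If it is neutral and not free, use the given witness for its base, which precedes $F$.
\item Otherwise it has smaller level than $F$, and we recurse.
\end{itemize}
The recursion has depth at most $q$, so all norms are at most $n^{P^q}$. Each application of the lemma therefore uses at most $\Lambda^2$ lines and creates at most $\Lambda$ facts, and each free fact needs at most $\Lambda$ lines. By induction, a fact of level $h$ met in the recursion needs at most $(2\Lambda)^h\Lambda$ lines. This proves the claim.

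\emph{Neutral facts.} Process $\NN$ in an order compatible with $\prec$. Take an optimal tree for the current fact $F$. If it is a single leaf, define a witness directly. Otherwise both children of the root precede $F$. By Lemma~\ref{lemma:signs}, their effects have absolute value less than $2K$, so their norms are at most $(C+4)K\leq n_0$. A neutral child is a lift of a member of $\NN$ that has already been processed. Any other child is handled by the claim. Hence $F$ needs at most $2T(n_0)+1$ new lines.

Finally, $(S_0,s,t)$ is a lift of a member of $\NN$ or is covered by the claim. The whole program has at most
\[|\NN|\cdot(2T(n_0)+1)+T(\max\{n_0,s,t\})\]
lines. This is exponential, because $P$ and $\log n_0$ are exponential and $q\leq\size(\GG)$.
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem~\ref{theorem:main}]
Guess a program of the length given by Theorem~\ref{theorem:certificate}, and check that its lines respect the rules of $\GG$. A complete tree yields one word, and a segment yields one word on each side of its hole. Line by line, compute for each of these words $\alpha$ its sum $\sigma(\alpha)$ and its least prefix sum $\mu(\alpha)$, using
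\[\mu(\alpha\beta)=\min\{\mu(\alpha),\;\sigma(\alpha)+\mu(\beta)\}.\]
In a program with $m$ lines the words have length at most $2^m$. So the numbers have $O(m+\log U)$ bits, and the computation takes exponential time. Accept if some line defines a complete tree of $S_0$ with $\sigma=t-s$ and $\mu\geq-s$.
\end{proof}

In particular, every positive instance has a run of at most doubly exponential length. Remark~\ref{remark:tight} shows that this bound is tight.

\section{The Lower Bound}
\label{section:lower}
We reduce from square tiling, which is \NEXP-complete~\cite{Furer,vEB}. The input is a number $k\geq1$ in unary and a set of tiles. A tile has a color from $[0,p-1]$ on each of its four sides, where $p\geq2$. The question is whether the $2^k\times2^k$ square can be tiled so that adjacent sides have equal colors and all boundary sides have color $0$.

The notation of this section is independent of the earlier constants. Put $m=2^k$ and $n=m^2$, and number the cells from $0$ to $n-1$, row by row from the bottom. The grammar will check the boundary and the horizontal constraints. The counter will check that the north color of cell $\tau$ equals the south color of cell $\tau+m$. For readability we use long right-hand sides and binary terminals.

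\subsection{Multiplications and Tests}
Define the integers
\[Z=36p\cdot9^k+1,\qquad Y=Z^{2k+1},\qquad Q=64pZY^2,\]
and the fractions
\[c_h=1+\frac{3^hp}{Z},\qquad u_h=1+\frac{3^h}{Q},\qquad u=u_0,\]
for $h\in[0,2k+2]$. All these fractions are at most $5/4$, and $u_k\leq c_0$. Since $(1+x)^2\leq1+3x$ for $0\leq x\leq1$, we have $c_h\geq c_{h-1}^2$ and $u_h\geq u_{h-1}^2$ for $h\geq1$.

\emph{Multiplications.} For integers $b\geq a\geq1$, consider the rules
\[\Mul_{a,b}\rightarrow(-a)\;\Mul_{a,b}\;(+b)\;\mid\;0.\]
From input $x$, the possible outputs are $x+j(b-a)$ with $0\leq j\leq x/a$. The \emph{ratio} of this operation is $b/a$. Its \emph{loss} is the ratio times the input, minus the output. Thus
\begin{equation}
\label{eq:loss}
\text{loss}=\Bigl(\frac ba-1\Bigr)(x-ja)\geq\Bigl(\frac ba-1\Bigr)(x\bmod a).
\end{equation}
The \emph{greedy} choice $j=\lfloor x/a\rfloor$ gives equality, and a loss less than $b$. For a fraction $\rho\geq1$ we write $\Mul(\rho)$ for $\Mul_{a,b}$, where $\rho=b/a$ in lowest terms. Let $R$ be the largest numerator of the fractions $\rho$ for which $\Mul(\rho)$ occurs below. These fractions depend only on $k$ and $p$. Put
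\[\eta=40n^2RZQ,\qquad\Omega=16pZY\eta.\]

\emph{Tests.} For a color $z$, put $o_z=\eta+\Omega-z\Omega/p$ and
\[\Test(z)\rightarrow(+o_z)\;\Mul_{\Omega,c_0\Omega}\;(-c_0o_z).\]
These terminals are integers, because $Z$ divides $\eta$ and $\Omega/p$. We regard a test as a single operation of ratio $c_0$, with its loss defined as before. By~\eqref{eq:loss}, on input $x$ we have
\begin{equation}
\label{eq:test}
\text{loss}\geq\frac pZ\bigl((x+o_z)\bmod\Omega\bigr),
\end{equation}
with equality for the greedy choice. So the loss can be small only if $x$ is close to $z\Omega/p$ modulo $\Omega$.

\subsection{The Grammar}
The ratio of a sequence of operations is the product of their ratios. For $h\in[1,2k]$, let
\begin{align*}
\Fwd_0&\rightarrow\Mul(u), &\Fwd_h&\rightarrow\Fwd_{h-1}\,\Fwd_{h-1},\\
\Bwd_0&\rightarrow0, &\Bwd_h&\rightarrow\Bwd_{h-1}\,\Bwd_{h-1}\,\Mul(u_h/u_{h-1}^2).
\end{align*}
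Then $\Fwd_h$ has ratio $u^{2^h}$ and $\Bwd_h$ has ratio $u_h/u^{2^h}$. This is the telescoping product of~\cite{CLLLM20}. It lets us decrease the exponent of $u$ although all ratios are at least $1$.

A cell with south color $z$ and north color $z'$ is processed by
\begin{align*}
\Cell(z,z')\rightarrow{}&\Test(z)\;\Fwd_k\;\Test(z')\;\Bwd_k\\
&\Mul(u)\;\Mul\bigl(c_2/(c_0^2u_k)\bigr).
\end{align*}
The last fraction is at least $1$, since $c_2\geq c_1^2\geq c_0^2u_k$. The ratio of $\Cell(z,z')$ is $c_2u$.

The nonterminal $\Row_h^{\beta\gamma}(w,e)$ generates $2^h$ horizontally matching tiles whose outer west and east colors are $w$ and $e$. The flags $\beta,\gamma\in\{0,1\}$ mark the bottom row and the top row. For each tile with colors $w,e,z,z'$ on its west, east, south and north sides, we add
\[\Row_0^{\beta\gamma}(w,e)\rightarrow\Cell(z,z'),\]
provided that $\beta=1$ implies $z=0$ and that $\gamma=1$ implies $z'=0$. Abbreviate $\Mul(c_{h+2}/c_{h+1}^2)$ by $\Mul_h$. For all colors $w,x,e$ and all flags, we add
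\begin{align*}
\Row_h^{\beta\gamma}(w,e)&\rightarrow\Row_{h-1}^{\beta\gamma}(w,x)\;\Row_{h-1}^{\beta\gamma}(x,e)\;\Mul_h,\\
\Block_k^{\beta\gamma}&\rightarrow\Row_k^{\beta\gamma}(0,0),\\
\Block_{h'}^{\beta\gamma}&\rightarrow\Block_{h'-1}^{\beta0}\;\Block_{h'-1}^{0\gamma}\;\Mul_{h'},\\
\Body&\rightarrow\Block_{2k}^{11}\;\Bwd_{2k},
\end{align*}
where $h\in[1,k]$ and $h'\in[k+1,2k]$.

By induction, a $\Row$ or $\Block$ with subscript $h$ has ratio $c_{h+2}u^{2^h}$. Hence $\Body$ has ratio $\rho=c_{2k+2}u_{2k}\leq2$, and $\rho ZQ$ is an integer. The start symbol has the rules
\[S_0\rightarrow(+ZQ)\;S_0\;(-\rho ZQ)\;\mid\;\Body\;(+\eta).\]
It follows that $0$ can be covered from $0$ if and only if the following holds.
\begin{itemize}
\item[$(\dagger)$] For some multiple $\xi\in\bbn$ of $ZQ$, the nonterminal $\Body$ leads from $\xi$ to a value at least $\rho\xi-\eta$.
\end{itemize}

\subsection{Correctness}
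A derivation from $\Body$ selects $n$ tiles that satisfy the boundary and the horizontal constraints, and every such selection arises. It performs $2n$ tests and at most $n(2m+3)\leq5n^2$ other multiplications.

Consider a run of $\Body$ from $\xi$. At a point between operations, the \emph{scale} $\lambda\in[1,2]$ is the product of the ratios so far, and the \emph{deficit} is $\lambda\xi$ minus the counter value. An operation multiplies the deficit by its ratio and then adds its loss. So the deficit never decreases, and it lies between the sum of the losses so far and twice that sum.

At the start of cell $\tau$, the scale is $u^\tau\prod_hc_{h+2}$, where $h$ ranges over the positions of the ones in the binary expansion of $\tau$. Give the two tests of this cell the \emph{addresses} $\tau$ and $\tau+m$. The scale just before a test with address $i$ is then $u^i$ times a product of at most $2k+1$ fractions $c_h$. Their numerators and their denominator $Z$ are all congruent to $1$ modulo $p$. So this scale has the form
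\begin{equation}
\label{eq:scale}
\lambda=u^i\,\frac{\nu}{Y},\qquad\nu\in[1,2Y],\qquad\nu\equiv1\pmod p.
\end{equation}

\begin{lemma}[Soundness]
\label{lemma:soundness}
If $(\dagger)$ holds, then the square can be tiled.
\end{lemma}

\begin{proof}
The final deficit is at most $\eta$, hence so are all deficits and all losses. Consider an operation $\Test(z)$ with address $i$ and input $x$. By~\eqref{eq:test}, we have $(x+o_z)\bmod\Omega\leq\eta Z/p$. Since $0\leq\lambda\xi-x\leq\eta$, the number $\lambda\xi$ is within $\eta Z$ of $z\Omega/p$ modulo $\Omega$. With $y_i=\xi u^i/(\Omega Y)$, equation~\eqref{eq:scale} turns this into
\[\dist{\nu y_i-z/p}\leq\frac{\eta Z}{\Omega}=\frac1{16pY}.\]
Let $\Test(z')$ be another test with address $i$, and let $\nu'$ be its numerator in~\eqref{eq:scale}. Multiply the first estimate by $\nu'$ and the second by $\nu$, and subtract. The terms containing $y_i$ cancel, and we get
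\[\dist{(\nu'z-\nu z')/p}\leq\frac{\nu+\nu'}{16pY}<\frac1p.\]
Thus $\nu'z\equiv\nu z'\pmod p$, which gives $z=z'$. So tests with equal addresses have equal colors. These are exactly the vertical constraints.
\end{proof}

\begin{lemma}[Completeness]
\label{lemma:completeness}
If the square can be tiled, then $(\dagger)$ holds.
\end{lemma}

\begin{proof}
Take the derivation that selects the tiling. All its tests with address $i$ have the same color $z_i$. We first find $y\geq1$ with $py\in\bbn$ such that
\[\dist{yu^i-z_i/p}\leq1/Q\qquad\text{for all }i\in[0,n+m-1].\]
Start with $y=1+z_0/p$. For $i=1,2,\dots$ in turn, add $dQ^{i-1}$ to $y$, for a suitable $d\in[0,Q-1]$. This changes $yu^j$ by an integer for every $j<i$. It changes $yu^i$ by $d(Q+1)^i/Q$, which is $d/Q$ modulo $1$. So some $d$ achieves the estimate for $i$ and preserves the earlier ones.

Put $\xi=\Omega Yy$. This is a positive multiple of $\eta$, hence of $ZQ$. Perform all operations greedily. We show by induction that the deficit stays at most $\eta/2$. Since $\lambda\xi\geq\eta$, this also shows that the final subtraction in each test leaves the counter nonnegative.

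Before a test with address $i$ we have $\lambda\xi=\Omega\nu yu^i$, by~\eqref{eq:scale}. As $\nu\equiv1\pmod p$, this number is within $2Y\Omega/Q=\eta/2$ of $z_i\Omega/p$ modulo $\Omega$. The input $x$ is smaller than $\lambda\xi$ by at most $\eta/2$. Therefore $(x+o_{z_i})\bmod\Omega\leq3\eta/2$, and the test loses at most $2\eta p/Z$.

Since $Z\geq32np$, all tests together lose at most $4n\eta p/Z\leq\eta/8$. The other multiplications lose at most $5n^2R\leq\eta/8$ in total. So the deficit is at most $2(\eta/8+\eta/8)=\eta/2$.
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem~\ref{theorem:main}]
The grammar has polynomially many rules, and its terminals have polynomially many bits. By Lemmas~\ref{lemma:soundness} and~\ref{lemma:completeness}, it covers $0$ from $0$ if and only if the square can be tiled.

Replace each terminal $a\neq0$ by a nonterminal that generates $|a|$ copies of $+1$ or of $-1$, according to the sign of $a$. Repeated doubling does this with polynomially many nonrecursive rules. The only recursive rules are those of $S_0$ and of the $\Mul_{a,b}$, and each contains a single recursive call. So the grammar is thin, and it remains thin when its long rules are split into binary ones.
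\end{proof}

\begin{remark}
\label{remark:tight}
Doubly exponential counter values are unavoidable. With $Q'=Q+3^k$, consider
\[S\rightarrow(+Q)\;S\;(-Q')\;\mid\;(+Q)\;\Fwd_k\;\Bwd_k\;(-Q').\]
The ratio of $\Fwd_k\,\Bwd_k$ is $Q'/Q$, so covering $0$ from $0$ requires every loss to be zero. This is possible when the input of $\Fwd_k$ is a multiple of the product of the denominators of all multiplications performed. It also forces this input, which is positive, to be divisible by $Q^{2^k}$.
\end{remark}

\section{Conclusion}
\label{section:conclusion}
Reachability and coverability for 1-GVAS, and hence for one-di\-men\-sion\-al pushdown VASS, are \NEXP-complete. Restricting to thin grammars or to unary numbers does not change the complexity. Although reachability sets can be Ackermannian, runs of doubly exponential length always suffice, and they can be described in exponential space.

\emph{Future research.} Our reduction uses grammars whose index grows with the instance. For a fixed index we prove only the \NEXP{} upper bound, and the exact complexity remains open. It is natural to ask whether that case is in \PSPACE. Our upper bound also depends on dimension one in two places: effects are compared in a linear order in the descent lemma, and spines are runs of 2-VASS. The complexity of coverability for 2-GVAS is a next case to study.

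\appendix
\section{Proofs in Section~\ref{section:GVAS}}
\label{section:appendix}

\subsection{Effects}
We begin with the decomposition behind Parikh's theorem, for complete trees and segments at once. In a segment, \emph{mark} each nonterminal node according to whether it lies on the path to the hole, to the left of it, or to the right of it. In a complete tree, give all nodes the same mark. There are at most $3q$ marked symbols.

\begin{lemma}
\label{lemma:parikh}
Every complete tree or segment can be reduced to one of weight at most $N$, with the same set of marked symbols, by repeatedly removing cycles of weight at most $N$. The root and the hole of each removed cycle carry the same marked symbol.
\end{lemma}

\begin{proof}
Suppose some branch has more than $9q^2$ nonterminal nodes. Choose a subtree whose longest branch has exactly $9q^2+1$ of them. It has at most $2^{9q^2}$ leaves, so its weight is at most $N$. Some marked symbol occurs $3q+1$ times on that branch. The sets of marked symbols in the subtrees at these occurrences are nonempty and form a decreasing chain, so two consecutive sets are equal. Removing the cycle between the corresponding occurrences loses no marked symbol. When no long branch remains, the weight is at most $N$.
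\end{proof}

Each removed cycle can be inserted into the reduced tree any number of times, at a node with its marked symbol, independently of the other cycles. In a segment, each copy adds a fixed vector to the pair of left and right effects. This vector is the one that was subtracted when the cycle was removed.

\begin{proof}[Proof of Lemma~\ref{lemma:effects}]
Apply Lemma~\ref{lemma:parikh} to a complete tree of effect $e$. Keep one removed cycle for each nonzero effect $d\in[-N,N]$ that occurs. If $e_0$ is the effect of the reduced tree, then
\[e=e_0+\sum_dk_d\,d,\qquad k_d\in\bbn,\quad|e_0|\leq N.\]
Every other choice of the $k_d\in\bbn$ also gives a complete tree of $X$, of weight at most $N+N\sum_dk_d$.

(1) Among the choices with effect $e$, minimize $\sum_dk_d$. If $k_d,k_{d'}\geq N$ with $d>0>d'$, we could subtract $|d'|$ from $k_d$ and $d$ from $k_{d'}$. So for one of the two signs all $k_d$ are less than $N$. These cycles number at most $N^2$ and contribute at most $N^3$ in absolute value. The cycles of the other sign therefore number at most $|e|+N+N^3$. The weight is at most $4N^4(|e|+1)$. The tree is defined from the reduced tree and at most $2N$ powers of cycles.

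(2) We have $e-N\leq N^2\max_{d>0}k_d$. So $k_\delta\geq J$ for some $\delta\in[1,N]$, and we may replace $k_\delta$ by $k_\delta+j$.

(3) Reduce every $k_d$ modulo $m$. The weight is then at most $N+2N^2m$.

(4) If $e>N$, then some $d$ is positive.
\end{proof}

\subsection{High Inputs}

\begin{proof}[Proof of Lemma~\ref{lemma:high}(1)]
We first find a small pumping cycle at $X$. Some pumping cycle at $X$ exists: go from $X$ to a nonterminal that has one, repeat that cycle sufficiently often, and return.

Apply Lemma~\ref{lemma:parikh} to this cycle. Let $\mathbf{v}_0$ be the pair of left and right effects of the reduced cycle, and let $\mathbf{v}_1,\mathbf{v}_2,\dots$ be the vectors contributed by the removed cycles. Each $\mathbf{v}_i$, including $\mathbf{v}_0$, can be added to the reduced cycle any number of times, at a weight of at most $N$ per copy.

The linear forms $(a,b)\mapsto a$ and $(a,b)\mapsto a+b$ have absolute value at most $N$ on each $\mathbf{v}_i$. Both are positive on some nonnegative combination of the $\mathbf{v}_i$. By Carath\'eodory's theorem, this is a combination $x\mathbf{v}+x'\mathbf{v}'$ of two of them, with real $x,x'\geq0$. Consider the planar cone of all $(x,x')\geq(0,0)$ for which both forms are nonnegative on $x\mathbf{v}+x'\mathbf{v}'$. It is generated by at most two integer vectors with entries at most $N$. Each form is positive somewhere on the cone, so it is at least $1$ on the sum $(y,y')$ of these generators. Hence
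\[\mathbf{v}_0+(N+1)(y\mathbf{v}+y'\mathbf{v}')\]
is the pair of effects of a pumping cycle $\theta$ at $X$. Its weight is at most $N+4N^2(N+1)\leq5N^3$. Let $a\geq1$ be its left effect and $\gamma\in[1,5N^3]$ its effect.

If $e<15N^5$, then $l\geq D\geq C(e+1)$, and Lemma~\ref{lemma:effects}(1) gives the witness. Otherwise, Lemma~\ref{lemma:effects}(3) gives a complete tree $\TT$ of $X$ with weight at most $15N^5$ and effect $e'\equiv e\pmod\gamma$. Put $j=(e-e')/\gamma\geq0$. The tree $\theta^j[\TT]$ has effect $e$ and is defined by $\EXP\cdot\log(e+2)$ lines.

Run this tree from $l$. At the boundaries between the left parts of the copies of $\theta$, the counter is $l+ia\geq l$. At the boundaries between the right parts, it moves linearly from $l+ja+e'$ to $l+e$. So the counter never falls below $l-15N^5-5N^3\geq0$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lemma:high}(2)]
Let $Y\rightarrow Y'B$ be a rule that makes $\CC$ elastic. By Lemma~\ref{lemma:effects}(4), there is a tree of $B$ of weight at most $N$ into which we can insert a cycle $\theta'$ of weight at most $N$ and effect $\delta\in[1,N]$. Build a cycle $\theta$ at $X$ that passes through the rule and uses this tree for $B$. Using shortest connecting paths, and side trees of weight at most $N$, we give $\theta$ weight at most $2qN\leq N^2$.

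Put $\kappa=\lceil\log(e+2)\rceil$, $j=2N\kappa\delta$ and $w=3N^4\kappa$. If $e<w$, then $l\geq Cw\geq C(e+1)$, and Lemma~\ref{lemma:effects}(1) applies. So let $e\geq w$. By Lemma~\ref{lemma:effects}(3), there is a complete tree $\TT$ of $X$ with weight at most $3N^3$ and effect congruent to $e$ modulo $\delta$. The tree $\theta^j[\TT]$ has weight at most $w$. Since $\delta$ divides $j$, its effect $e'$ is also congruent to $e$ modulo $\delta$. We have $l\geq2w$, so this tree can be run from $l$. It remains to increase its effect by $e-e'\in[0,e+w]$, which is a multiple of $\delta$.

Visit the $j$ disjoint copies of the tree of $B$ from left to right, and insert copies of $\theta'$ into them. Suppose that the insertions so far have added $\sigma$ to the effect, and put $y=l-w+\sigma$. From the current tree of $B$ on, the counter is at least $y$. So we may insert any number of copies of $\theta'$ up to $\lfloor y/N\rfloor$ without making the counter negative.

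Inserting the maximal number multiplies $y$ by at least $1+1/(2N)$, since $y\geq N$. Doing so $j\geq2N\kappa$ times would multiply $y$ by at least $2^\kappa\geq e+2$. Initially $y\geq w$, so $\sigma$ would reach $(e+1)w\geq e+w$. Each copy adds exactly $\delta$, so we can stop when $\sigma=e-e'$. The resulting tree is a witness for $(X,l,l+e)$.
\end{proof}

\end{document}
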